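# A sharp height–discrepancy inequality for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baker and Petsche bounded the adelic discrepancy of a finite set on an elliptic curve by its canonical height. We prove such an inequality for polarized abelian varieties of any dimension. It is explicit, and its three leading coefficients are optimal. It gives a rate in the equidistribution theorem for small points at every place. At archimedean places it lowers the degree of Yap's exceptional divisor from $\varepsilon^{-8}$ to $\varepsilon^{-2}\log(1/\varepsilon)$ and allows Lipschitz test functions, for which the exponent $2$ is optimal. We also bound totally real and cyclotomic torsion polynomially in the Faltings height.

## 1. Introduction

### 1.1 Previous results

The main theorem of Baker and Petsche [BP] says that a set $Z$ of $N$ algebraic points on an elliptic curve $E$ has global discrepancy at most

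$$4\hat h(Z)+\frac1N\Big(\frac12\log N+\frac1{12}h(j_E)+\frac{16}5\Big).\tag{1}$$

They deduce equidistribution of small points at every place (see also [Pe]), and bounds for totally real and cyclotomic torsion. Comparable rates are known on $\mathbb P^1$ [FRL] and, by reduction to that case, on tori [DNS].

For abelian varieties of any dimension, equidistribution is due to Szpiro–Ullmo–Zhang [SUZ] at archimedean places and to Yuan [Yu] in general. The best rate I know of is Yap's [Ya, Theorem 1.3]. For an archimedean place, a smooth function $f$ and $\varepsilon>0$, he finds a divisor of degree $O(\varepsilon^{-8})$ outside which

$$\Big|\int f\,d\delta_P-\int f\,d\mu\Big|\ll(1+\|f\|_{C^3})\Big(\frac{\hat h(P)}{\varepsilon}+\varepsilon\Big).\tag{2}$$

Here $\delta_P$ is the uniform probability measure on the Galois orbit of $P$, and $\mu$ is Haar measure. I know of no earlier rate at finite places for general abelian varieties of dimension at least $2$.

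Looper [Lo] proved an Elkies-type lower bound in higher dimension using determinants; it has no discrepancy term. The related works [LY] and [GG] concern rational points over a fixed field.

### 1.2 The discrepancy

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. Let $L$ be a symmetric ample rigidified line bundle on $A$, with canonical metrics $\|\cdot\|_v$ and Néron–Tate height $\hat h$. Put

$$\chi=h^0(A,L),\qquad w_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]},\qquad h^+(A)=h_F(A)+\frac g2\log(2\pi^2).$$

Here $h_F$ is the stable Faltings height in Faltings' normalization. Bost showed that $h^+\ge0$ (see [GR]). Absolute values extend the usual ones on $\mathbb Q$, and we fix an embedding $\bar K\to\mathbb C_v$ for each $v$.

Each place $v$ gives a flat real torus, with Haar probability measure $\mu_v$.

* If $v\mid\infty$, the torus is $A(\mathbb C)$, with the metric given by the Riemann form of $L$.
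* If $v\nmid\infty$, the torus is the canonical skeleton $\Sigma_v$ of the Berkovich space $A_v^{\rm an}$, with the metric given by $L$ (see §2). Let $\rho:A_v^{\rm an}\to\Sigma_v$ be the retraction. The measure $\mu_v$ is the canonical measure on $A_v^{\rm an}$ [Gu].

Let $W$ be the quadratic Wasserstein distance: $W(\nu,\nu')^2$ is the least mean of $d(x,y)^2$ over all couplings of $\nu$ and $\nu'$. The function $W^2$ is convex in each argument. Put $W_v(\nu)=W(\nu,\mu_v)$ if $v\mid\infty$, and $W_v(\nu)=W(\rho_*\nu,\mu_v)$ otherwise.

Let $n\ge1$ and $N=h^0(L^n)=\chi n^g$. Call $Z=\{P_1,\dots,P_N\}\subset A(\bar K)$ **$n$-poised** if some translate of $Z$ lies on no divisor in $|L^n|$. There are two basic examples.

* If $g=1$ and $L=\mathcal O(O)$, every set of $n$ points is $n$-poised.
* By linear algebra, every set lying on no divisor in $|L^n|$ has an $n$-poised subset.

Write $\delta_Z$ for the uniform probability measure on $Z$, and $\hat h(Z)$ for the average height of its points.

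For a basis $s_1,\dots,s_N$ of $H^0(L^n)$, put $\Delta(x_1,\dots,x_N)=\det(s_i(x_j))$. At a finite place define

$$\|\Delta(x)\|_v^*=\sup\{\|\Delta(x')\|_v:\ x_j'\in A(\mathbb C_v),\ \rho(x_j')=\rho(x_j)\text{ for all }j\},$$

$$C_v(Z)=\frac2{nN}\inf_{\tau\in A(\mathbb C_v)}\log\frac{\|\Delta(Z+\tau)\|_v^*}{\|\Delta(Z+\tau)\|_v}\ \ge0 .$$

The *congruence discrepancy* $C_v$ does not depend on the basis. After enlarging $K$ so that $Z\subset A(K)$, define

$$D_v(Z)=\begin{cases}\frac\pi2\,W_v(\delta_Z)^2&\text{if }v\mid\infty,\\ W_v(\delta_Z)^2+C_v(Z)&\text{if }v\nmid\infty,\end{cases}\qquad\quad \mathcal D(Z)=\sum_vw_vD_v(Z).$$

### 1.3 New results

**Theorem 1.** *Every $n$-poised set $Z\subset A(\bar K)$ satisfies*

$$\mathcal D(Z)\le2\hat h(Z)+e_n,\qquad e_n:=\frac1n\Big(h^+(A)+\frac12\log N+g\log2\Big).$$

*For every $g$, none of the coefficients $2$, $1$, $\frac12$ of $\hat h(Z)$, $h^+(A)$, $\log N$ can be lowered.*

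For $g=1$ and $L=\mathcal O(O)$ we have $n=N$ and $h^+(E)\le h(j_E)/12+O(1)$. In that case our $D_v$ is exactly the local discrepancy of [BP] at every finite place (§6). At archimedean places a transport distance replaces their heat-kernel energy. So Theorem 1 carries (1) to all dimensions with no loss in the error term. Its novelty is the case $g\ge2$.

To state the consequences for Galois orbits, we attach constants $a_f,b_f$ to *test functions* $f$.

* If $v\mid\infty$, a test function is any real Lipschitz function. Put $a_f=\sqrt{2/\pi}\operatorname{Lip}(f)$ and $b_f=0$.
* If $v\nmid\infty$, a test function is $f=\frac1k\log\max_i\|t_i\|_v$, where the finitely many sections $t_i\in H^0(A_{\mathbb C_v},L^k)$ have no common zero. With $\Omega=\max f-\min f$, put $a_f=\sqrt{(g+2)\Omega}$ and $b_f=gk\Omega$. Differences of such functions are dense in $C(A_v^{\rm an})$ by Stone–Weierstrass.

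Let $\omega(P)$ be the least $n\ge 1$ such that $P$ lies on a divisor in $|L^n|$ defined over $K$.

**Theorem 2.** *Let $v$ be any place of $K$ and let $f$ be a test function at $v$.*

*(a) If $P\in A(\bar K)$ and $1\le n<\omega(P)$, then $\sum_{u}w_uW_u(\delta_P)^2\le2\hat h(P)+e_n$, the sum being over all places of $K$. Moreover*

$$\Big|\int f\,d(\delta_P-\mu_v)\Big|\le a_f\sqrt{\frac{2\hat h(P)+e_n}{w_v}}+\frac{b_f}n .$$

*(b) For all $n\ge1$ and $\varepsilon>0$ there is a divisor in $|L^{2n}|$, defined over $K$, outside which every $P\in A(\bar K)$ satisfies*

$$\Big|\int f\,d(\delta_P-\mu_v)\Big|\le\frac{a_f}2\Big(\frac{2\hat h(P)+e_n}{w_v\,\varepsilon}+\varepsilon\Big)+\frac{b_f}n .$$

Take $\varepsilon\le\frac12$ and $n=\lceil\varepsilon^{-2}\log(1/\varepsilon)\rceil$ in (b). Then $e_n=O(\varepsilon^2)$. We obtain (2) with a divisor of degree $O(\varepsilon^{-2}\log(1/\varepsilon))$ and with $\operatorname{Lip}(f)$ in place of the $C^3$ norm. The same rate holds at finite places. Proposition 9 shows that the archimedean exponents are optimal.

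Let $\mathbb Q^{\rm tr}$ be the field of totally real algebraic numbers.

**Theorem 3.** *There are $c,C>0$ depending only on $g$ with the following property. If $(A,L)$ is defined over $\mathbb Q^{\rm tr}$ and $H=\max(1,h^+(A),\log\chi)$, then*

$$\#\{P\in A(\mathbb Q^{\rm tr}):\hat h(P)\le c/H\}\le C\chi H^{2g}.$$

*Every non-torsion $P\in A(\mathbb Q^{\rm tr})$ has $\hat h(P)\ge cC^{-2}\chi^{-2}H^{-4g-1}$.*

**Corollary 4.** *If $A$ has dimension $g$ over any number field $K$ of degree $d$, then*

$$\#A(K(\mu_\infty))_{\rm tor}\le C(g,d)\max(1,h^+(A))^{8gd}.$$

For $g=1$, Theorem 3 has the same exponents as [BP]. The underlying finiteness statements are due to Zhang [Zh] and Ribet [Ri].

**Method.** We apply the product formula to $\Delta$. The use of such determinants follows [Lo] and the theory of Fekete points [BBW], [BE]. The main new steps are the local bounds in Propositions 6 and 7 and Lemma 8. They are combined by averaging over all translates of $Z$, which removes every error term depending on the shape of the local tori.

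## 2. Results used

**Bost's formula** ([Bo, §4]; see also [Pa, §3]). After a finite extension of $K$, there is a basis $s_1,\dots,s_N$ of $H^0(A,L^n)$ with two properties. First, $\|s_i\|_v\le1$ on $A(\mathbb C_v)$ for every finite $v$. Second,

$$\frac1N\sum_{v\mid\infty}w_v\log\det G_v=h^+(A)-\frac12\log N,\tag{3}$$

where $G_v$ is the Gram matrix of the $s_i$ in $L^2(\mu_v)$.

To get this form of the statement, take a basis of the lattice of sections of a Moret-Bailly model. The lattice is free after a finite extension, and (3) is the formula for its slope. The lattice is independent of the model and compatible with base change. Any given algebraic point extends to a section of some such model, and there the model metric is the canonical one. So $\|s_i\|_v\le1$ at all algebraic points, and hence everywhere by density.

**Non-archimedean uniformization** ([BL]; see [FRSS, §§3–4], [GS, §4], [dJS]). Let $v$ be finite. Then $A^{\rm an}_v=\mathcal E^{\rm an}/\Gamma$, where $\mathcal E$ is an extension of an abelian variety with good reduction by a torus of some rank $r$. Tropicalization maps $\mathcal E^{\rm an}$ onto $\mathbb R^r$, and $\Sigma_v=\mathbb R^r/\Gamma$.

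On $\mathcal E^{\rm an}$, the canonical metric of $L$ is the pullback of a model metric from the abelian part, multiplied by $e^{-q(u)}$. Here $u$ is the tropicalization and $q(u)=\frac12|u|^2+(\text{affine})$ for a Euclidean norm $|\cdot|$. This norm defines our metric on $\Sigma_v$. For a Tate curve with $L=\mathcal O(O)$, the circle $\Sigma_v$ has length $\sqrt{\log|j_E|_v}$.

We use three standard consequences.

**(U1)** The map $\rho$ is a homomorphism on $A(\mathbb C_v)$, and it maps $A[m]$ onto $\Sigma_v[m]$.

**(U2)** Let $s$ be a section of an ample line bundle with a canonical metric, and let $x\in A(\mathbb C_v)$. Then
$$\|s(\rho x)\|=\sup\{\|s(x')\|:x'\in A(\mathbb C_v),\ \rho x'=\rho x\}.$$
Up to constant factors, canonical metrics are preserved by tensor operations and translations.

**(U3)** For each $k\ge 1$ there is a decomposition $H^0(A_{\mathbb C_v},L^k)=\bigoplus_cV_c$, indexed by finitely many points $c\in\Sigma_v$, such that for $s=\sum s_c$ and $u\in\Sigma_v$,
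$$\|s(u)\|=\max_c\|s_c\|_{\sup}\,e^{-k\,d(u,c)^2/2}.$$

Statement (U3) is the Fourier expansion of theta functions. On the skeleton, the norm of $s$ is the maximum of the norms of its Fourier terms. The term of character $m$ has norm proportional to $e^{-\langle m,u\rangle-kq(u)}$, hence to $e^{-k|u-c_m|^2/2}$ for a centre $c_m$ depending only on $m$. The group $\Gamma$ permutes the terms isometrically and translates their centres. Grouping the terms by $c_m\bmod\Gamma$ gives (U3).

## 3. Archimedean places

Write $A(\mathbb C)=V/\Lambda$, and let $|z|^2$ be the Riemann form of $L$. The lattice $\Lambda$ has covolume $\chi$. Let $\mathsf e$ be the imaginary part of the Riemann form of $L^n$. It is non-degenerate, and integral on $\Lambda$.

By Appell–Humbert, the sections of $L^n$ are the functions $F(z)=\theta(z)e^{-\pi n|z|^2/2}$, with $\theta$ entire, such that
$$F(z+\lambda)=\alpha(\lambda)e^{i\pi\mathsf e(z,\lambda)}F(z)\qquad(\lambda\in\Lambda).$$
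Here $\alpha$ is a fixed semicharacter. The canonical norm is $|F|$.

Let $F_1,\dots,F_N$ be orthonormal for $\mu=\mu_v$. Put $\mathbf k(z)=(F_i(z))_i\in\mathbb C^N$ and $\Pi(z,w)=\sum_iF_i(z)\overline{F_i(w)}$.

**Lemma 5.** *For all $z\in V$,*
$$\int|\Pi(y+z,y)|^2\,d\mu(y)=N^2\sum_{\lambda\in\Lambda}e^{-\pi n|z-\lambda|^2}.$$

*Proof.* The Bargmann–Fock reproducing formula gives
$$F(z)=n^g\int_VF(w)\,e^{i\pi\mathsf e(z,w)}e^{-\pi n|z-w|^2/2}\,dw.$$
Folding this integral onto $V/\Lambda$ shows that the kernel
$$N\sum_\lambda\alpha(\lambda)\,e^{i\pi\mathsf e(w,\lambda)+i\pi\mathsf e(z,w+\lambda)}\,e^{-\pi n|z-w-\lambda|^2/2}$$
reproduces sections with respect to $\mu$. As a function of $w$, its complex conjugate is a Poincaré series, hence a section. So this kernel is $\Pi(z,w)$.

At the pair $(y+z,y)$, the phase of the term indexed by $\lambda$ is
$$e^{i\pi\mathsf e(z,y)}\cdot\alpha(\lambda)e^{i\pi\mathsf e(z,\lambda)}\cdot e^{2\pi i\mathsf e(y,\lambda)}.$$
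The first factor does not depend on $\lambda$, and the second does not depend on $y$. The last factors are distinct characters of $V/\Lambda$. Parseval's identity gives the result. ∎

**Proposition 6.** *Let $\Delta_0$ be the determinant formed from an orthonormal basis. For any $x_1,\dots,x_N\in A(\mathbb C)$, with empirical measure $\delta_x$,*
$$\frac2N\int\log\|\Delta_0(x+\tau)\|\,d\mu(\tau)\le\log(2^gN)-\frac{\pi n}2W(\delta_x,\mu)^2 .$$

*Proof.* Let $b(y)=|\mathbf k(y)|^2$, and let $\beta$ be the probability measure $b\mu/N$. We have $\int\mathbf k\mathbf k^*d\mu=I$. So for a positive definite Hermitian matrix $Q$, concavity of the logarithm gives the Berezin–Lieb inequality

$$\frac1N\log\det Q=\frac1N\int\mathbf k^*(\log Q)\mathbf k\,d\mu\le\int\log\frac{\mathbf k^*Q\mathbf k}{b}\,d\beta.\tag{4}$$

Put $\kappa=\pi n/2$. Fix real numbers $a_1,\dots,a_N$ with mean $\bar a$, and let
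$$\varphi(y)=\max_j\big(a_j-\kappa\,d(x_j,y)^2\big).$$
Take $Q=\sum_je^{a_j}\mathbf k(x_j+\tau)\mathbf k(x_j+\tau)^*$. Then $\det Q=e^{N\bar a}\|\Delta_0(x+\tau)\|^2$. Also
$$\mathbf k(y)^*Q\mathbf k(y)\le e^{\varphi(y-\tau)}R_\tau(y),\qquad R_\tau(y):=\sum_je^{\kappa d(x_j+\tau,y)^2}|\Pi(x_j+\tau,y)|^2 .$$
By (4) and Jensen's inequality,

$$\frac2N\log\|\Delta_0(x+\tau)\|+\bar a\le\int\varphi(y-\tau)\,d\beta(y)+\log\Big(\frac1N\int R_\tau\,d\mu\Big).\tag{5}$$

This also holds, trivially, when the determinant vanishes.

Now integrate over $\tau$. The first term on the right becomes $\int\varphi\,d\mu$. For the second, Lemma 5 and the inequality $d(z,0)\le|z-\lambda|$ give
$$\frac1N\iint R_\tau\,d\mu\,d\mu(\tau)=N^2\int e^{\kappa d(z,0)^2}\sum_\lambda e^{-\pi n|z-\lambda|^2}d\mu(z)\le\frac{N^2}\chi\int_Ve^{-\pi n|z|^2/2}dz=2^gN.$$
Applying Jensen's inequality in $\tau$ to (5), we get
$$\frac2N\int\log\|\Delta_0(x+\tau)\|\,d\mu(\tau)\le\log(2^gN)-\Big(\bar a-\int\varphi\,d\mu\Big).$$
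By Kantorovich duality, the supremum of $\bar a-\int\varphi\,d\mu$ over all choices of the $a_j$ is $\kappa W(\delta_x,\mu)^2$. ∎

## 4. Finite places

Fix a finite place $v$, and let $\mathcal O$ be the valuation ring of $\mathbb C_v$.

**Proposition 7.** *Suppose $\Delta$ is formed from a basis with $\|s_i\|_{\sup}\le1$. Then there is a probability measure $\gamma$ on $\Sigma_v$ such that, for all $x\in A(\mathbb C_v)^N$,*
$$\frac2N\log\|\Delta(x)\|^*\le-n\,W(\rho_*\delta_x,\gamma)^2 .$$

*Proof.* By (U3), the components $s_{i,c}$ have sup norm at most $1$. For each $c$ they span a finitely generated torsion-free $\mathcal O$-submodule of $V_c$, which is therefore free.

Bases of these modules together form a basis $\sigma_1,\dots,\sigma_N$ of $H^0(L^n)$, with $\sigma_i\in V_{c_i}$ and $\|\sigma_i\|_{\sup}\le1$. Each $s_i$ is an $\mathcal O$-linear combination of these sections. Hence $\|\Delta(x)\|\le\|\det(\sigma_i(x_j))\|$.

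By (U2) and (U3), $\|\sigma_i(x_j)\|\le e^{-n\,d(\rho x_j,c_i)^2/2}$. The ultrametric inequality gives
$$\log\|\Delta(x)\|\le-\frac n2\min_{p\in S_N}\sum_jd(\rho x_j,c_{p(j)})^2\le-\frac{nN}2W(\rho_*\delta_x,\gamma)^2,$$
where $\gamma=\frac1N\sum_i\delta_{c_i}$. The right side depends only on the points $\rho x_j$, so it also bounds $\log\|\Delta(x)\|^*$. ∎

The next lemma shows that $C_v$ measures congruences: if it is small, few points of $Z$ are $v$-adically close to any divisor of small degree.

**Lemma 8.** *Let $Z$ be $n$-poised and let $0\ne t\in H^0(A_{\mathbb C_v},L^k)$. Put*
$$\psi(x)=\log\frac{\|t(\rho x)\|}{\|t(x)\|}\in[0,\infty],\qquad \alpha(\eta)=\delta_Z\{\psi>\eta\}.$$
*Then*
$$C_v(Z)\ge\frac1{gk}\int_0^\infty\Big(\alpha(\eta)-\frac{gk}n\Big)_+^2\,d\eta .$$

*Proof.* Fix $\tau$ with $\Delta(Z+\tau)\ne0$. Let $M$ be the pullback of $L^n$ under translation by $\tau$, and put $U=H^0(M)$. Then $x\mapsto\Delta(x+\tau)$ is an alternating tensor in $U^{\otimes N}$.

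Filter $U$ by $U_a=t^aH^0(M\otimes L^{-ka})$ for $0\le ka<n$, and $U_a=0$ for $ka\ge n$. Put $\kappa=gk/n$. By Riemann–Roch,
$$\operatorname{codim}U_a=N\big(1-(1-ka/n)_+^g\big)\le N\kappa a.$$
Applying (U2) to $s/t^a$ gives

$$\|s(x)\|\le e^{-a\psi(x)}\|s(\rho x)\|\qquad(s\in U_a),\tag{6}$$

with the convention $0\cdot\infty=0$.

Fix $0<\vartheta<1$. For each $j$, non-archimedean Gram–Schmidt gives a basis of $U$ that is adapted to the filtration and $\vartheta$-orthogonal for the norm $s\mapsto\|s(\rho P_j)\|$. The latter means that the norm of any linear combination is at least $\vartheta$ times the norm of its largest term.

Expand the tensor using the $j$-th basis in the $j$-th factor. Consider a nonzero term $\xi\,\sigma_1\otimes\dots\otimes\sigma_N$ of the expansion, with $\xi\in\mathbb C_v$. Taking suprema in one variable at a time and using (U2), we get

$$\|\Delta(Z+\tau)\|^*\ge\vartheta^N|\xi|\prod_j\|\sigma_j(\rho P_j)\|.\tag{7}$$

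Let $a_j$ be the largest $a$ with $\sigma_j\in U_a$. The tensor is alternating and $\xi\neq0$, so the coordinate functionals of $\sigma_1,\dots,\sigma_N$ are linearly independent. Those with $a_j<a$ vanish on $U_a$. Hence $\#\{j:a_j<a\}\le N\kappa a$. It follows that
$$\begin{aligned}\sum_ja_j\psi(P_j)&=\int_0^\infty\sum_{a\ge1}\#\{j:\psi(P_j)>\eta,\ a_j\ge a\}\,d\eta\\&\ge N\int_0^\infty\sum_{a\ge1}(\alpha(\eta)-\kappa a)_+\,d\eta\ \ge\ \frac N{2\kappa}\int_0^\infty(\alpha(\eta)-\kappa)_+^2\,d\eta=:J.\end{aligned}$$

By (6) and (7), each term of the expansion has norm at most $\vartheta^{-N}e^{-J}\|\Delta(Z+\tau)\|^*$ at $(P_1,\dots,P_N)$. By the ultrametric inequality, so does their sum. Let $\vartheta\to1$ and take the infimum over $\tau$. This gives $C_v(Z)\ge2J/(nN)$, which is the claim. ∎

**A bound for test functions.** For every place $v$, every test function $f$ at $v$ and every $n$-poised $Z$, we claim that

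$$\Big|\int f\,d(\delta_Z-\mu_v)\Big|\le a_f\sqrt{D_v(Z)}+\frac{b_f}n.\tag{8}$$

If $v\mid\infty$, the left side is at most $\operatorname{Lip}(f)W_v(\delta_Z)$, which is (8). Now let $v$ be finite and $f=\frac1k\log\max_i\|t_i\|$.

By (U3), the lift of $f|_{\Sigma_v}$ to $\mathbb R^r$ is a locally finite maximum of functions $b-\frac12|u-c|^2$. If one of them attains the maximum at $u$, then $f(c)\ge b=f(u)+\frac12|u-c|^2$. So its gradient at $u$ has length $|u-c|\le\sqrt{2\Omega}$. Thus $f|_{\Sigma_v}$ is $\sqrt{2\Omega}$-Lipschitz, and
$$\Big|\int f\circ\rho\,d\delta_Z-\int f\,d\mu_v\Big|\le\sqrt{2\Omega}\;W_v(\delta_Z).$$

Next choose $t=\sum\xi_it_i$, with $\xi_i\in\mathcal O$, such that $\|t(\rho P_j)\|=\max_i\|t_i(\rho P_j)\|$ for all $j$. This is possible because each $j$ excludes only a proper linear subspace over the residue field, which is infinite. On $Z$ we then have $0\le f\circ\rho-f\le\min(\Omega,\psi/k)$. By Cauchy–Schwarz and Lemma 8,
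$$0\le\int(f\circ\rho-f)\,d\delta_Z\le\int_0^\Omega\alpha(k\eta)\,d\eta\le\frac{gk\Omega}n+\sqrt{g\Omega\,C_v(Z)} .$$
Add the two estimates and use $\sqrt2\,W_v+\sqrt{gC_v}\le\sqrt{(g+2)D_v}$. This proves (8).

## 5. The global inequalities

### Proof of the inequality in Theorem 1

Enlarge $K$ so that $Z\subset A(K)$ and Bost's basis exists, and form $\Delta$ from that basis. Let
$$T_m=\{\tau\in A[m]:\Delta(Z+\tau)\neq0\}.$$
This set is Galois stable. Since $Z$ is poised, the zeros of $\tau\mapsto\Delta(Z+\tau)$ form a closed null set in $A(\mathbb C)$. Hence $\#T_m/\#A[m]\to1$. So $T_m$ equidistributes to $\mu_v$ for $v\mid\infty$. By (U1), its image under $\rho$, counted with multiplicity, equidistributes to $\mu_v$ for finite $v$.

Let $I_v(m)$ be the average of $\frac2N\log\|\Delta(Z+\tau)\|_v$ over $\tau\in T_m$. The value $\Delta(Z+\tau)$ is a nonzero element of $\bigotimes_jL^n|_{P_j+\tau}$, and $\hat h(P_j+\tau)=\hat h(P_j)$. Computing these heights with the canonical metrics gives

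$$\sum_vw_vI_v(m)=-2n\hat h(Z).\tag{9}$$

Let $v\mid\infty$. The function being averaged is upper semicontinuous, and $\|\Delta\|^2=\det(G_v)\|\Delta_0\|^2$. So Proposition 6 gives
$$\limsup_{m\to\infty}I_v(m)\le\frac1N\log\det G_v+\log(2^gN)-nD_v(Z).$$

Let $v\nmid\infty$. Write $\gamma_u$ for the translate of $\gamma$ by $-u$. Proposition 7 and the definition of $C_v$ give
$$\frac2N\log\|\Delta(Z+\tau)\|_v\le-nW(\rho_*\delta_Z,\gamma_{\rho\tau})^2-nC_v(Z)\le0.$$
The middle expression is a continuous function of $\rho\tau$, and $\int\gamma_u\,d\mu_v(u)=\mu_v$. By convexity of $W^2$,
$$\limsup_{m\to\infty}I_v(m)\le-nD_v(Z).$$

Let $S$ be a finite set of places containing the archimedean ones. The terms of (9) outside $S$ are nonpositive, so we may discard them. Letting $m\to\infty$ and using (3), we get
$$-2n\hat h(Z)\le h^+(A)-\tfrac12\log N+\log(2^gN)-n\sum_{v\in S}w_vD_v(Z).$$
Since $S$ is arbitrary, the inequality follows. ∎

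### Proof of Theorem 2

Let $Z$ be $n$-poised and rational over a finite Galois extension $K'/K$. Write $\mathbb E_\sigma$ for the average over $\operatorname{Gal}(K'/K)$. With $u$ running over the places of $K$,
$$\mathcal D(Z)=\sum_uw_u\,\mathbb E_\sigma D_u(\sigma Z),\qquad\mathbb E_\sigma\delta_{\sigma Z}=\frac1N\sum_{P\in Z}\delta_P .$$
Theorem 1, inequality (8) and concavity of the square root give

$$\Big|\frac1N\sum_{P\in Z}\int f\,d(\delta_P-\mu_v)\Big|\le a_f\sqrt{\frac{2\hat h(Z)+e_n}{w_v}}+\frac{b_f}n.\tag{10}$$

By Galois descent, a Galois-stable set that lies on a divisor in $|L^n|$ lies on one defined over $K$.

(a) Since $n<\omega(P)$, the orbit of $P$ has an $n$-poised subset $Z$. For this set, $\hat h(Z)=\hat h(P)$ and $\mathbb E_\sigma\delta_{\sigma Z}=\delta_P$. The first claim follows from Theorem 1 and convexity of $W^2$. The second claim is (10).

(b) Let $S^\pm$ be the Galois-stable set of points $P$ at which $\pm\int f\,d(\delta_P-\mu_v)$ exceeds the stated bound. That bound is affine in $\hat h(P)$, and $\sqrt y\le\frac12(y/\varepsilon+\varepsilon)$ for $y\ge0$. An $n$-poised subset of $S^+$ or of $S^-$ would therefore contradict (10). So each of $S^+$ and $S^-$ lies on a divisor in $|L^n|$ defined over $K$. Take the sum of these two divisors. ∎

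## 6. Dimension one and optimality

### Agreement with Baker–Petsche at finite places

Let $A=E$ be an elliptic curve and $L=\mathcal O(O)$. Let $v$ be finite and put $\ell_v=\log^+|j_E|_v$. Baker and Petsche decompose the Néron function as $\lambda_v(P-Q)=i_v(P,Q)+j_v(P,Q)$. Here $i_v\ge0$ is an intersection term and $j_v$ factors through the skeleton.

The divisor of $\Delta$ on $E^N$ is $\sum_{i<j}\{x_i=x_j\}+\{\sum x_j=O\}$. Therefore
$$-\log\|\Delta(x)\|_v=\sum_{i<j}\lambda_v(x_i-x_j)+\lambda_v\Big(\sum_jx_j\Big)+\text{const}.$$
Moving the $x_j$ generically in their fibres over the skeleton makes all the $i_v$-terms vanish and leaves the $j_v$-terms unchanged. A generic translation of $Z$ makes $i_v(\sum P_j,O)$ vanish. Hence
$$C_v(Z)=N^{-2}\sum_{i\ne j}i_v(P_i,P_j),$$
which is their congruence discrepancy.

On a circle of length $\sqrt{\ell_v}$ one has $W(\nu,\mu_v)^2=\ell_v\sum_{k\neq0}|\hat\nu(k)|^2/(2\pi k)^2$ (see [Gr]). This is their retraction discrepancy. So $D_v$ is their local discrepancy:

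$$D_v(Z)=\frac1{N^2}\sum_{i\neq j}\lambda_v(P_i-P_j)+\frac{\ell_v}{12N}.\tag{11}$$

### Optimality of the coefficients in Theorem 1

First let $g=1$. Take $Z=E[m]$, so that $n=N=m^2$. Letting $P\to O$ in the distribution relation $\sum_{T\in E[m]}\lambda_v(P+T)=\lambda_v(mP)$ gives $\sum_{T\ne O}\lambda_v(T)=-\log|m|_v$. By (11),
$$\mathcal D(Z)\ge\frac1n\Big(\frac12\log N+\frac1{12}\sum_{v\nmid\infty}w_v\ell_v\Big).$$
Choose $j_E=1/q$ with $q$ a positive integer. Then $\sum_{v\nmid\infty} w_v\ell_v=\log q$ and $h^+(E)=\frac1{12}\log q+O(1)$. So $\mathcal D(Z)\ge e_n-O(1/n)$ uniformly in $m$ and $q$, while $\hat h(Z)=0$. Letting $q\to\infty$, or $m\to\infty$, shows that the coefficients of $h^+$ and $\log N$ are optimal.

Next take $E/\mathbb Q$ of positive rank and $Z=\{P,-P\}$. Let $P\in E(\mathbb Q)$ have height tending to infinity, with $2P$ staying away from $O$ in $E(\mathbb R)$. Then (11) gives
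$$\mathcal D(Z)\ge\tfrac12\hat h(2P)-O(1)=2\hat h(Z)-O(1).$$
So the coefficient $2$ is optimal.

For general $g$, use $Z^g\subset E^g$ with the product polarization. The evaluation matrix of a product set is a Kronecker product. So $Z^g$ is $n$-poised, and its determinant is the product of the $n^{g-1}$-th powers of $g$ one-dimensional determinants.

Restricting the supremum in $\|\Delta\|^*$ to product configurations gives $C_v(Z^g)\ge gC_v(Z)$. Projecting couplings to the factors gives $W_v(\delta_{Z^g})^2\ge gW_v(\delta_Z)^2$. Finally, $\hat h$ and $e_n$ are both multiplied by exactly $g$. So the examples carry over, and the proof of Theorem 1 is complete. ∎

### Optimality for Galois orbits

**Proposition 9.** *Fix $(A,L)$ over $K$ and a place $v\mid\infty$. Implied constants may depend on these.*

*(i) Every $P\in A(\bar K)$ satisfies*
$$\frac1{\omega(P)}\ll W_v(\delta_P)^2\ll\hat h(P)+\frac{\log2\omega(P)}{\omega(P)}.$$

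*(ii) Fix $C>0$. For arbitrarily small $\varepsilon$ there is a $1$-Lipschitz $f$ with the following property. Any divisor outside which $|\int f\,d(\delta_P-\mu_v)|\le C(\hat h(P)/\varepsilon+\varepsilon)$ has degree $\gg_C\varepsilon^{-2}$.*

*(iii) For every $m\ge1$ there are a $1$-Lipschitz $f$ and points $P$ with $\omega(P)$ arbitrarily large such that $\hat h(P)\ll m^{-2}$ and $|\int f\,d(\delta_P-\mu_v)|\gg m^{-1}$. So the square root of the height in Theorem 2(a) is necessary.*

*Proof.* Let $Y$ be an effective divisor of degree $\delta\ge1$, and let $s>0$ be small. By Lelong's inequality, $Y$ has volume $\gg s^{2g-2}$ in each ball of radius $s/2$ centred on $Y$. Its total volume is $\ll\delta$. So a maximal $s$-separated subset of $Y$ has $\ll\delta s^{2-2g}$ points, and the $s$-neighbourhood of $Y$ has measure $\ll\delta s^2$. Taking $s$ to be a small multiple of $\delta^{-1/2}$ gives

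$$W_v(\nu)^2\gg1/\delta\quad\text{for every probability measure $\nu$ supported on }Y.\tag{12}$$

(i) The lower bound is (12). The upper bound is Theorem 2(a) with $n=\omega(P)-1$, and it is trivial if $\omega(P)=1$.

(ii) Let $f$ be the distance to $A[m]$. Then $\int f\,d\mu_v=c_0/m$ for a constant $c_0>0$. For $\varepsilon=c_0/(2Cm)$, every point of $A[m]$ violates the estimate, so the divisor contains $A[m]$. Since $W_v(\delta_{A[m]})\ll1/m$, its degree is $\gg m^2$ by (12).

(iii) Choose a finite $K$-morphism $\phi:A\to\mathbb P^g$ with $\phi^*\mathcal O(1)=L^3$. The preimage of the compact torus $\{|x_0|=\dots=|x_g|\}$ misses some ball, with centre $z_0$ and radius $s$. Let
$$f(z)=m^{-1}\big(s-d(mz,z_0)\big)_+.$$
This function is $1$-Lipschitz and has mean $\gg1/m$.

Choose $P$ with $\phi(mP)=(1:\zeta_1:\dots:\zeta_g)$, where the $\zeta_i$ are roots of unity of distinct large prime orders $p_i$. Then $\hat h(P)\ll m^{-2}$, and $f$ vanishes on the orbit of $P$.

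The conjugates of $(\zeta_1,\dots,\zeta_g)$ form a product grid with sides $p_i-1$. Such a grid lies on no hypersurface of degree less than $\min_i(p_i-1)$. Pushing divisors forward by $\phi\circ[m]$ shows that $\omega(P)\to\infty$ as $\min_ip_i\to\infty$. ∎

I do not know whether the logarithm in (i) can be removed.

## 7. Totally real points

In this section implied constants depend only on $g$. For an abelian subvariety $B\subset A_{\bar{\mathbb Q}}$, put $\chi(B)=h^0(B,L|_B)$. We use three known facts.

**(F1) The matrix lemma** [GR, Théorème 1.1]. Let $r_v$ be the length of a shortest nonzero period of $A$ at $v$. Then $\sum_{v\mid\infty}w_vr_v^{-2}\ll H$. By Cauchy–Schwarz, $\sum_{v\mid\infty}w_vr_v^2\gg1/H$.

**(F2)** We have $h^+(B)\le h^+(A)+\log\chi(B)$. Indeed, the isogeny $B\times B^\perp\to A$ has degree at most $\chi(B)^2$. An isogeny changes $h^+$ by at most half the logarithm of its degree, and $h^+$ is additive and nonnegative.

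**(F3) The zero estimate** [Ph], [Na]. Let $b=\dim B\ge1$, and let $X\subset B$ be a finite set containing $0$. Suppose the $b$-fold sum $X+\dots+X$ lies on the divisor of a nonzero section of $L^n|_B$. Then there is an abelian subvariety $B'\subsetneq B$ with
$$\#\big((X+B')/B'\big)\,\chi(B')\ll n^{\,b-\dim B'}\chi(B).$$

### Proof of Theorem 3

*Step 1: totally real sets have large discrepancy.* Let $B\neq0$, and let $Z\subset B\cap A(\mathbb Q^{\rm tr})$ be poised for $(B,L|_B)$. We do not assume that $B$ is defined over $\mathbb Q^{\rm tr}$.

At each archimedean place, $(A,L)$ is defined over $\mathbb R$, and complex conjugation is an isometry of $A(\mathbb C)$ that fixes $Z$ pointwise. The homomorphism $z\mapsto z-\bar z$ maps $B(\mathbb C)$ onto a real subtorus $T$ of $A(\mathbb C)$. This subtorus has positive dimension, because conjugation is antilinear. The map sends $Z$ to $0$ and is $2$-Lipschitz for the intrinsic metric of $T$.

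The nonzero periods of $T$ have length at least $r_v$. So a ball of radius $s\le r_v/2$ in $T$ has Haar measure at most $2s/r_v$. Therefore
$$4W_v(\delta_Z)^2\ge\int_Td(y,0)^2dy\ge\int_0^{r_v/2}2s\Big(1-\frac{2s}{r_v}\Big)ds=\frac{r_v^2}{12}.$$
By (F1), $\mathcal D(Z)\ge c_1/H$ for some $c_1=c_1(g)>0$.

*Step 2: small points lie on a divisor.* Let
$$S=\{P\in A(\mathbb Q^{\rm tr}):\hat h(P)\le c_1/(4H)\}.$$
Suppose $\log\chi(B)\ll H$. If $S\cap B$ has an $n$-poised subset, then Step 1, Theorem 1 for $B$, and (F2) give
$$\frac{c_1}{2H}\ll\frac{H+\log n}n.$$
This is false for a suitable $n\ll H^2$. For that $n$, the set $S\cap B$ lies on the divisor of a nonzero section of $L^n|_B$.

*Step 3: descent.* Put $c=c_1/(4^{g+1}g^2)$. Let $X_0\subset A(\mathbb Q^{\rm tr})$ be any finite set that contains $0$ and whose points have height at most $c/H$.

We construct abelian subvarieties $A=B_0\supsetneq B_1\supsetneq\cdots$ and sets $X_i\subset B_i\cap A(\mathbb Q^{\rm tr})$ containing $0$. The points of $X_i$ will have height at most $4^ic/H$, and

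$$\#X_i\le\#X_0,\qquad\#X_0\cdot\chi(B_i)\ll\#X_i\cdot\chi\,H^{2(g-\dim B_i)}.\tag{13}$$

These conditions hold for $i=0$. Suppose they hold for some $i$ with $B_i\ne0$. Then (13) gives $\log\chi(B_i)\ll H$. Sums of at most $g$ points of $X_i$ lie in $S\cap B_i$. By Step 2 and (F3), there is $B_{i+1}\subsetneq B_i$ such that the number $q$ of cosets of $B_{i+1}$ meeting $X_i$ satisfies
$$q\,\chi(B_{i+1})\ll H^{2(\dim B_i-\dim B_{i+1})}\chi(B_i).$$
One of these cosets contains at least $\#X_i/q$ points of $X_i$. Subtract one such point from all of them, and call the resulting set $X_{i+1}$. The height bound is multiplied by at most $4$, and (13) holds for $i+1$.

After at most $g$ steps we reach $B_i=0$ and $\#X_i=1$. Then (13) reads $\#X_0\le C\chi H^{2g}$, which is the first assertion.

Let $P\in A(\mathbb Q^{\rm tr})$ be non-torsion. By the first assertion, some multiple $mP$ with $0\le m\le C\chi H^{2g}$ has height greater than $c/H$. This gives the second assertion. ∎

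### Proof of Corollary 4

We use restriction of scalars, as in [Zh]. Let $A'=\operatorname{Res}_{K(i)/\mathbb Q}A_{K(i)}$. It has dimension $g'\le2gd$, and $h^+(A')\le2d\,h^+(A)$. Since $\mathbb Q(\mu_\infty)\subset\mathbb Q^{\rm tr}(i)$, the group $A(K(\mu_\infty))$ embeds in $A'(\mathbb Q^{\rm tr})$.

By Zarhin's trick, $A''=(A'\times A'^\vee)^4$ is principally polarized over $\mathbb Q$. So it carries a symmetric ample line bundle over $\mathbb Q$ with $\chi=2^{8g'}$. Also $h^+(A'')=8h^+(A')$. Theorem 3 gives
$$\big(\#A'(\mathbb Q^{\rm tr})_{\rm tor}\big)^4\le\#A''(\mathbb Q^{\rm tr})_{\rm tor}\ll_{g,d}\max(1,h^+(A))^{16g'}.$$
Taking fourth roots proves the corollary. ∎

## References

[BP] M. Baker, C. Petsche, *Global discrepancy and small points on elliptic curves*, Int. Math. Res. Not. (2005).

[BBW] R. Berman, S. Boucksom, D. Witt Nyström, *Fekete points and convergence towards equilibrium measures on complex manifolds*, Acta Math. 207 (2011).

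[BE] S. Boucksom, D. Eriksson, *Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry*, Adv. Math. 378 (2021).

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[Bo] J.-B. Bost, *Intrinsic heights of stable varieties and abelian varieties*, Duke Math. J. 82 (1996).

[dJS] R. de Jong, F. Shokrieh, *Canonical local heights and Berkovich skeleta*, arXiv:2405.17826.

[DNS] C. D'Andrea, M. Narváez-Clauss, M. Sombra, *Quantitative equidistribution of Galois orbits of small points in the N-dimensional torus*, Algebra Number Theory 11 (2017).

[FRL] C. Favre, J. Rivera-Letelier, *Équidistribution quantitative des points de petite hauteur sur la droite projective*, Math. Ann. 335 (2006).

[FRSS] T. Foster, J. Rabinoff, F. Shokrieh, A. Soto, *Non-Archimedean and tropical theta functions*, Math. Ann. 372 (2018).

[GG] Z. Gao, K. Gu, *Uniformity in rational torsion and small points on abelian varieties*, arXiv:2608.22285.

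[GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014).

[Gr] C. Graham, *Irregularity of distribution in Wasserstein distance*, J. Fourier Anal. Appl. 26 (2020).

[GS] W. Gubler, S. Stadlöder, *Monge–Ampère measures for toric metrics on abelian varieties*, Publ. Math. Besançon (2023).

[Gu] W. Gubler, *Non-archimedean canonical measures on abelian varieties*, Compos. Math. 146 (2010).

[Lo] N. Looper, *Arakelov–Green's functions for dynamical systems on projective varieties*, arXiv:2404.06981.

[LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Na] M. Nakamaye, *Multiplicity estimates on commutative algebraic groups*, J. reine angew. Math. 607 (2007).

[Pa] F. Pazuki, *Theta height and Faltings height*, Bull. Soc. Math. France 140 (2012).

[Pe] C. Petsche, *Nonarchimedean equidistribution on elliptic curves with global applications*, Pacific J. Math. 242 (2009).

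[Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).

[Ri] K. Ribet, *Torsion points of abelian varieties in cyclotomic extensions*, Enseign. Math. 27 (1981).

[SUZ] L. Szpiro, E. Ullmo, S. Zhang, *Équirépartition des petits points*, Invent. Math. 127 (1997).

[Ya] J. W. Yap, *Quantitative equidistribution of small points for canonical heights*, arXiv:2410.21679.

[Yu] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).

[Zh] S. Zhang, *Equidistribution of small points on abelian varieties*, Ann. of Math. 147 (1998).
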